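\documentclass{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newcommand\cC{{\cal C}}
\newcommand\cD{{\cal D}}
\newcommand\cE{{\cal E}}
\newcommand\cF{{\cal F}}
\newcommand\cH{{\cal H}}
\newcommand\cL{{\cal L}}
\newcommand\cT{{\cal T}}
\newcommand\Tr{{\rm Tr}}
\newcommand\Csp{\cC_{\rm sp}}

\begin{document}

\title{Simplicity and Factoriality for Ergodic Actions of the Quantum Groups $A_u(Q)$ and $B_u(Q)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
Pinzari and Roberts associated ergodic actions of $A_u(Q)$ and $B_u(Q)$ with solutions of the conjugate equations. We show that, if $Q$ has size at least $3$, the reduced algebra of each of these actions, and of every other ergodic action of these quantum groups, is simple, has a unique KMS state and generates a factor. If infinite dimensional, the factor is of type $II_1$ or $III$. There is no further condition on $Q$, and the bound on its size is optimal. For the translation action of $B_u(Q)$ we also show that the factor is full and find its type, confirming an expectation of Vaes and Vergnioux.
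\end{abstract}

\section{Introduction}

The invariant state of an ergodic action of a compact group is a trace \cite{HLS}, and Wassermann proved that $SU(2)$ acts ergodically only on von Neumann algebras of type $I$ \cite{Wassermann}. Boca extended the basic theory to compact quantum groups, where the invariant state is in general just a KMS state \cite{Boca}. Wang then found ergodic actions of $A_u(Q)$ on Cuntz algebras and on injective factors of types $II_1$ and $III$ \cite{Wang}. Bichon, De Rijdt and Vaes obtained further actions from monoidal equivalences \cite{BRV}.

Pinzari and Roberts showed that a normalized solution of the conjugate equations in any tensor $C^*$--category yields an ergodic action of $A_u(Q)$, and of $B_u(Q)$ if the solution is self-conjugate, whenever the trace of $Q$, respectively of $Q^*Q$, has the right value \cite[Theorems 3.1 and 3.2]{PR}. Their theorems prescribe the spectral spaces but leave the structure of the algebra open. De Commer and Yamashita later classified the ergodic actions of $S_\mu U(2)$, and with them those of the monoidally equivalent $B_u(Q)$, by weighted graphs \cite{DY}. The class is very large: every connected graph of bounded degree and norm at least $2$ occurs. Ergodic actions of free quantum groups on commutative algebras are studied in \cite{FTW}.

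Work on simplicity and factoriality has concentrated on the translation action. For $A_u(Q)$, Banica proved that the reduced $C^*$--algebra is simple \cite{Banica} and Vaes that the von Neumann algebra is a full factor \cite[Appendix]{DFY}. Anderson-Sackaney and Vergnioux derived uniqueness of the KMS state from a quantum form of Powers' averaging property \cite{AV}. For $B_u(Q)$, with $Q$ of size $n\geq3$, Vaes and Vergnioux obtained a full factor when $\sqrt5\,\|Q\|^2\leq\Tr(Q^*Q)$ and a simple $C^*$--algebra when $8\|Q\|^8\leq3\,\Tr(Q^*Q)$. They expected both conditions to be superfluous \cite{VV}. Non-injectivity is also known when $n^2>\Tr(Q^*Q)+2$ \cite{DFY}. As far as we know, these restrictions have not been removed.

Our aim is to prove simplicity and factoriality for {\it every} ergodic action of $A_u(Q)$ or $B_u(Q)$ and {\it every} $Q$ of size $n\geq3$. This covers the actions of \cite{PR} and settles the question of \cite{VV}.

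As in the work of Powers \cite{Powers}, Banica, and Vaes and Vergnioux, the proof is by averaging. An ergodic algebra need not contain the coefficients of any representation, so we average over a long spectral multiplet instead. The main new point is to weight the two halves of the multiplet differently. This keeps the averaging maps bounded both in norm and with respect to the invariant state, whatever the action. We use the Fock space and the relations of the Temperley--Lieb subproduct systems of Habbestad and Neshveyev \cite{HN}. Lemma 4.1 is in the spirit of the appendix of \cite{VV}, and Lemma 2.1 sharpens an inequality used in \cite{AV}. Estimates related to Proposition 4.2 were obtained in the Kac case by Freslon and Vergnioux \cite{FV}.

Section 2 fixes notation and Section 3 states the results. Section 4 treats certain partial traces on the Fock space, and Section 5 expands multiplets as sums over paths. Section 6 constructs the averaging maps and proves the theorems on general actions. Section 7 deals with the translation action. An estimate on characters, needed only for the type of the factor, is left to the Appendix.

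\section{Preliminaries}

\noindent{\bf 2.1 The quantum groups}\medskip

Throughout, $G$ is either $A_u(Q)$, with $Q>0$ and $\Tr(Q)=\Tr(Q^{-1})$, or $B_u(Q)$, with $Q\overline Q=\pm I$. Here $Q\in M_n({\mathbb C})$ and, unless otherwise stated, $n\geq3$. The defining representation $u$ and its conjugate $\bar u$ will be called {\it letters}. For $B_u(Q)$ there is just one letter, $u=\bar u$.

For each letter $a$ there is an orthonormal basis $(e_j)_{j\in J_a}$ of $H_a$ such that the intertwiners
$$R_a=\sum_{j\in J_a}\epsilon_jF_j^{1/2}\,e_j\otimes e_{\bar j}\in(\iota,a\otimes\bar a)$$
satisfy $(R_a^*\otimes1)(1\otimes R_{\bar a})=\pm1$, see \cite[Section 8]{PR}. Here $j\mapsto\bar j$ is an involution taking $J_a$ to $J_{\bar a}$, $\epsilon_j=\pm1$ and $F_{\bar j}=F_j^{-1}>0$. The $F_j$ are the eigenvalues of $Q^{\pm1}$, respectively of $Q^*Q$. Define $d$, $q\in(0,1)$, $f$ and $\theta$ by
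$$d=\sum_{j\in J_a}F_j=\sum_{j\in J_a}F_j^{-1}=q+q^{-1},\qquad f=\max_{j\in J_u\cup J_{\bar u}}F_j,\qquad\theta=qf.$$

\noindent{\bf 2.1 Lemma} {\sl $\kappa:=1-\theta/(1-q^2)$ is strictly positive. In particular, $\theta<1$.}\medskip

\noindent{\it Proof} Apply the Cauchy--Schwarz inequality to the $n-1$ numbers $F_j$ that remain when $f$ is omitted. This gives $(d-f)(d-f^{-1})\geq(n-1)^2\geq4$. Hence $f+f^{-1}\leq d-3/d<d-q=q^{-1}$. Thus $f^{-1}>q$ and $f<q^{-1}-q$.\medskip

For a word $w=a_1\cdots a_k$ write $|w|=k$, $\bar w=\bar a_k\cdots\bar a_1$ and $H^w=H_{a_1}\otimes\cdots\otimes H_{a_k}$. This space has the product basis $e_j$, $j\in J_w$. For such a multi-index, $F_j$ and $\epsilon_j$ denote products and $\bar j=(\bar j_k,\dots,\bar j_1)$. The operator $F:e_j\mapsto F_je_j$ commutes with all intertwiners. Applying $\Tr(F^{-1}\,\cdot\,)$ to a leftmost tensor factor of an intertwiner, or $\Tr(F\,\cdot\,)$ to a rightmost one, gives an intertwiner.

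A {\it cap} is an operator $R_a^*$ acting on two adjacent conjugate letters. Let $H_w\subset H^w$ be the intersection of the kernels of the caps and $P_w$ its projection. Banica showed that the $H_w$ form a complete set of inequivalent irreducibles and that
$$H_w\otimes H_y\simeq\bigoplus_{w=w_1z,\ y=\bar zy_1}H_{w_1y_1},\eqno(2.1)$$
see \cite{Banica0}, \cite{Banica}. Set $d_w=\Tr(F^{\pm1}P_w)$ and $\Lambda_a(y)=d_y/d_{ay}$. By (2.1), $\Lambda_a(y)=1/d$ unless $y$ begins with $\bar a$, whereas $\Lambda_a(\bar ay)=(d-\Lambda_{\bar a}(y))^{-1}$. By induction, $\Lambda_a\leq q$. Wenzl's recursion says that $P_{ay}=1\otimes P_y$ unless $y=\bar ay'$, and in that case
$$P_{ay}=1\otimes P_y-\Lambda_{\bar a}(y')\,(1\otimes P_y)(R_aR_a^*\otimes1)(1\otimes P_y).\eqno(2.2)$$

\noindent{\bf 2.2 Ergodic actions}\medskip

Let $G$ act ergodically on a unital $C^*$--algebra $\cC$, with invariant state $\varphi$. We recall some facts from \cite{Boca}, \cite{BRV} and \cite[Section 2]{PR}. A {\it multiplet} of type $w$ is an intertwiner $c:H^w\to\cC$ vanishing on $H^w\ominus H_w$, and we write $c_j=c(e_j)$. The multiplets of a given type form a finite dimensional space. Their entries span a dense $^*$--subalgebra $\Csp$ on which $\varphi$ is faithful. Let $(\cH,\Omega)$ be the GNS space of $\varphi$. The image $\cC_r$ of $\cC$ in $B(\cH)$ is the {\it reduced} algebra. It carries an ergodic action with the same spectral spaces. Put $M=\cC_r''$.

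The {\it conjugate} of $c$ is the multiplet of type $\bar w$ given by $\bar c_{\bar j}=\epsilon_jF_j^{-1/2}c_j^*$. The sums $\sum_jc_jc_j^*$ and $\sum_jF_j^{-1}c_j^*c_j$ are scalars. Diagonalizing these two quadratic forms simultaneously and using Schur's lemma, one finds that $\Csp$ is spanned by the entries of multiplets having a {\it weight} $W>0$, in the sense that
$$\varphi(c_jb)=WF_j\,\varphi(bc_j),\qquad b\in\cC_r.\eqno(2.3)$$
Weights multiply under products of multiplets, and $\bar c$ has weight $W^{-1}$. We call $c$ {\it normalized} if $\sum_jc_jc_j^*=1$. In that case
$$\sum_jF_j^{-1}c_j^*c_j=W^{-1},\qquad\varphi(c(\psi)^*c(\psi))=\frac{\|P_w\psi\|^2}{Wd_w}.\eqno(2.4)$$
The state $\varphi$ is faithful on $M$, with modular group $\sigma_t(c_j)=(WF_j)^{it}c_j$. Right multiplication by an element of $\Csp$ is bounded on $\cH$. A {\it KMS state} is a state of $\cC_r$ satisfying (2.3) in place of $\varphi$, with the same weights.

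\section{The main results}

\noindent{\bf 3.1 Theorem} {\sl Let $G$ be $A_u(Q)$ or $B_u(Q)$ with $Q\in M_n({\mathbb C})$, $n\geq3$, and let $G$ act ergodically on a unital $C^*$--algebra $\cC$.
\begin{description}
\item{a)} The reduced algebra $\cC_r$ is simple.
\item{b)} The invariant state $\varphi$ is the only KMS state of $\cC_r$, and $M$ is a factor.
\item{c)} If $\cC$ is infinite dimensional, $\sigma_t$ is inner only when it is the identity. Thus $M$ is of type $II_1$ if $\varphi$ is a trace and of type $III$ otherwise.
\end{description}}

The bound on $n$ cannot be lowered. For $n=2$ the family $B_u(Q)$ contains the group $SU(2)$. The quantum group $A_u(I_2)$ acts ergodically on the algebra generated by the coefficients of $\bar u\otimes u$, which is $C(SO(3))$ \cite{Banica}.

Applying Theorem 3.1 to the actions constructed in \cite[Theorems 3.1 and 3.2]{PR}, we get the following stronger form of these existence theorems.\medskip

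\noindent{\bf 3.2 Corollary} {\sl Let $x$ be an object of a tensor $C^*$--category with irreducible tensor unit, and let $Q\in M_n({\mathbb C})$, $n\geq3$.
\begin{description}
\item{a)} Suppose $R\in(\iota,x^2)$ satisfies $(R^*\otimes1_x)(1_x\otimes R)=\pm1_x$, that $Q\overline Q=\pm I$ with the same sign, and that $\Tr(Q^*Q)=\|R\|^2$. Then $B_u(Q)$ acts ergodically on a simple $C^*$--algebra in which $u^r$ has spectral space $(\iota,x^r)$ for each $r\geq0$.
\item{b)} Suppose $R,\overline R$ solve the conjugate equations for $x$, that $Q>0$, and that $\Tr(Q)=\Tr(Q^{-1})=\|R\|^2=\|\overline R\|^2$. Then $A_u(Q)$ acts ergodically on a simple $C^*$--algebra in which each monomial $w(u,\bar u)$ has spectral space $(\iota,w(x,\bar x))$.
\end{description}
In both cases the invariant state is factorial and is the unique KMS state.}\medskip

The translation action of $B_u(Q)$ is the case $x=u$ of a), in the category of Hilbert spaces. Here we can say more.\medskip

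\noindent{\bf 3.3 Theorem} {\sl For every $Q$ of size $n\geq3$, the reduced $C^*$--algebra of $B_u(Q)$ is simple and its von Neumann algebra is a full factor. Let $\Gamma\subset{\mathbb R}_+^*$ be the group generated by the products of two eigenvalues of $Q^*Q$. The factor is of type $II_1$ if $\Gamma$ is trivial, of type $III_\lambda$ if $\Gamma=\lambda^{\mathbb Z}$ with $0<\lambda<1$, and of type $III_1$ otherwise.}\medskip

The proofs rest on the following averaging property.\medskip

\noindent{\bf 3.4 Theorem} {\sl There are constants $0<\gamma_0\leq\gamma_1$, depending only on $G$, such that for each ergodic action on an infinite dimensional $\cC$ there is a sequence of maps $\Psi$ of the form $\Psi(b)=\sum_jb_jbb_j^*$, finite sums with $b_j\in\Csp$, satisfying
\begin{description}
\item{a)} $\gamma_0\leq\Psi(1)\leq\gamma_1$,
\item{b)} $\|\Psi(b)-\varphi(b)\Psi(1)\|\to0$ along the sequence, for each $b\in\cC_r$,
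\item{c)} $\gamma_0\,\omega\leq\omega\circ\Psi\leq\gamma_1\,\omega$ for each KMS state $\omega$.
\end{description}}

\section{Partial traces on the Fock space}

Let $\cF=\bigoplus_yH_y$, the sum being over all words, and let $\Omega_0$ be the unit vector of the empty word. Bounded functions of words act diagonally on $\cF$. For $\xi\in H^z$ define $s_\xi\eta=P_{zy}(\xi\otimes\eta)$, $\eta\in H_y$, and write $s_j=s_{e_j}$. Then $s_\xi s_{\xi'}=s_{\xi\otimes\xi'}$ and $s_\xi=s_{P_z\xi}$. For each letter $a$ there are two intertwiners from $\cF$ to $H_a\otimes\cF$,
$$S_a^-=\sum_{j\in J_a}e_j\otimes s_j^*,\qquad S_a^+=\sum_{j\in J_a}\epsilon_jF_j^{1/2}\,e_j\otimes s_{\bar j}\Lambda_{\bar a}^{1/2}.$$
The first is the inclusion $H_{ay}\subset H_a\otimes H_y$ and vanishes on words not beginning with $a$. The second is an isometry taking $H_y$ into $H_a\otimes H_{\bar ay}$. By (2.2) their range projections add up to $1$. Hence, as in \cite{HN}, for $j,l\in J_a$,
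$$\sum_{j\in J_a}F_j^{-1}s_j^*s_j=\Lambda_a^{-1},\qquad s_l^*s_j=\delta_{lj}-\epsilon_l\epsilon_j(F_lF_j)^{1/2}s_{\bar l}\Lambda_{\bar a}s_{\bar j}^*,\eqno(4.1)$$
whilst $s_l^*s_j=0$ if $l$ and $j$ belong to different letters. We write $z^{(p)}$ for the word $z$ with its first $p$ letters deleted.\medskip

\noindent{\bf 4.1 Lemma} {\sl Let $z$ be a word beginning with $a$, $\xi\in H_z$ a unit vector and $j\in J_a$. Then
$$s_\xi^*s_\xi\geq\kappa,\qquad\|s_j^*s_\xi-s_{(e_j^*\otimes1)\xi}\|\leq q^{|z|-1},\qquad\kappa\,d_zd_y\leq d_{zy}\leq d_zd_y.$$}

\noindent{\it Proof} Let $k=|z|$, take a unit vector $\eta\in H_y$ and put $\zeta=\xi\otimes\eta$. The projections $\Pi_p=1^{\otimes p}\otimes P_{z^{(p)}y}$, $0\leq p\leq k$, increase with $p$, and $\Pi_k\zeta=\zeta$. Let $A_p$ be the cap on the letters $p$ and $p+1$ of $zy$, or zero if there is no such cap. By (2.2),
$$\Pi_{p-1}=\Pi_p-\lambda_p\Pi_pA_p^*A_p\Pi_p,\qquad0\leq\lambda_p\leq q.$$
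Let $p<k$. The operators $A_p$ and $\Pi_{p+1}$ act on disjoint sets of letters, $A_p\zeta=0$, and $A_pA_{p+1}^*$ is $\pm1$ or $0$. Substituting the formula for $\Pi_p$ in terms of $\Pi_{p+1}$, we get $\|A_p\Pi_p\zeta\|\leq q\|A_{p+1}\Pi_{p+1}\zeta\|$. As $\zeta$ is a product vector, the Cauchy--Schwarz inequality gives $\|A_k\zeta\|^2\leq f$. Therefore
$$\|(\Pi_p-\Pi_{p-1})\zeta\|^2=\lambda_p\|A_p\Pi_p\zeta\|^2\leq\theta q^{2(k-p)}.$$
Summing over $p$ gives $\|\Pi_0\zeta\|^2\geq\kappa$, the first assertion. The case $p=1$ gives the second. For the third, compute $\Tr(FP_{zy})$ in a basis of product eigenvectors of $F$ in $H_z\otimes H_y$.\medskip

For $t\in{\mathbb R}$ and $b\in B(\cF)$ define
$$\cL_z^t(b)=\frac1{d_z}\sum_{j\in J_z}F_j^{1+it}\,s_j^*\,b\,s_j,\qquad\cL_z=\cL_z^0.$$
The sum can equally be taken over an orthonormal basis of $H_z$ consisting of eigenvectors of $F$. Hence $\|\cL_z^t\|\leq1$ and, by Lemma 4.1,
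$$\kappa\leq\cL_z(1)\leq1.\eqno(4.2)$$

Let $\cD$ be the $C^*$--algebra of bounded functions $g$ of words such that $\sup_y|g(zy)-g(z)|\to0$ as $|z|\to\infty$. It contains $\Lambda_a$, because $r\mapsto(d-r)^{-1}$ is a strict contraction of $[0,q]$. Let $\cT$ be the $^*$--algebra generated by $\cD$ and the $s_j$. An element of $\cD$ can be moved to the right past $s_j$ or $s_j^*$. It is then replaced by a shifted function, which lies in $\cD$ and has no larger norm. By (4.1), $\cT$ is therefore spanned by the monomials $s_\alpha s_\beta^*g$, where $\alpha,\beta$ are multi-indices and $g\in\cD$.\medskip

\noindent{\bf 4.2 Proposition} {\sl Let $b\in\cT$. As $|z|\to\infty$,
\begin{description}
\item{a)} $\|\cL_z(b)-(\Omega_0,\cL_z(b)\Omega_0)\,\cL_z(1)\|\to0$,
\item{b)} $\|\cL_z^t(b)\|\to0$ if $F^{it}$ is not a scalar on $H_u$.
\end{description}}

\noindent{\it Proof} Fix words $z_\nu$ with $|z_\nu|\to\infty$ and unit vectors $\zeta_\nu\in\cF$, and take limits along a free ultrafilter. Let $a_1a_2\cdots$ be the letterwise limit of the $z_\nu$ and put
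$$r_p=\lim\frac{d_{z_\nu^{(p+1)}}}{d_{z_\nu^{(p)}}}\leq q,\qquad\omega_p^t(b)=\lim\,(\zeta_\nu,\cL^t_{z_\nu^{(p)}}(b)\zeta_\nu).$$
The norm of an operator is at most twice its numerical radius, so it suffices to study these functionals. They satisfy
$$\omega_p^{-t}(b^*)=\overline{\omega_p^t(b)},\qquad\omega_p^t(bg)=\omega_p^t(b)\lim g(z_\nu^{(p)}),\quad g\in\cD,\eqno(4.3)$$
$$\omega_p^t(s_jb)=\begin{cases}r_pF_j^{1+it}\,\omega_{p+1}^t(bs_j)&\text{if }j\in J_{a_{p+1}},\\0&\text{otherwise.}\end{cases}\eqno(4.4)$$
The second part of (4.3) holds because $\cL_z^t(bg)=\cL_z^t(b)\,g(z\,\cdot)$. For (4.4), write
$$\cL_z^t(s_jb)=d_z^{-1}\sum_\xi(s_j^*s_\xi)^*\,b\,s_{F^{1+it}\xi},$$
with $\xi$ running over an eigenbasis of $H_z$. This vanishes unless $j$ belongs to the first letter of $z$. In that case Lemma 4.1 lets us replace $s_j^*s_\xi$ by $s_{(e_j^*\otimes1)\xi}$, with a total error of at most $q^{|z|-1}\|b\|$. Since $s_\xi=0$ for $\xi\perp H_z$, the new sum can be taken over the product basis of $H^z$. It equals $d_{z^{(1)}}d_z^{-1}F_j^{1+it}\cL_{z^{(1)}}^t(bs_j)$, which proves (4.4).

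We claim that {\it uniformly bounded functionals $\omega_p^{\pm t}$ satisfying (4.3) and (4.4) vanish on $\cT$ if they all vanish at $1$.} Let $\mu_\ell$ be the supremum of $|\omega_p^{\pm t}(s_\alpha s_\beta^*)|$ over all $p$ and all $\alpha,\beta$ with $|\alpha|+|\beta|=\ell$. Suppose $\ell\geq1$ and $\mu_{\ell'}=0$ for $\ell'<\ell$. By (4.3) we need only consider monomials with $\alpha=(j,\alpha')$ non-empty. Then (4.4) gives
$$|\omega_p^{\pm t}(s_\alpha s_\beta^*)|\leq\theta\,|\omega_{p+1}^{\pm t}(s_{\alpha'}s_\beta^*s_j)|.$$
If $\beta$ is empty, this is at most $\theta\mu_\ell$. If $|\beta|=k\geq1$, apply (4.1) $k$ times. The intermediate factors cancel because $F_lF_{\bar l}=1$. Modulo shorter monomials, $s_{\alpha'}s_\beta^*s_j$ is therefore zero or
$$\pm(F_jF_{\beta_k})^{1/2}\,s_{\alpha'}s_{\bar\beta_k}s_{\beta_{k-1}}^*\cdots s_{\beta_1}^*s_{\bar j}^*\,g,\qquad g\in\cD,\quad\|g\|\leq q^k.$$
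As $fq^k\leq\theta$, we get the bound $\theta^2\mu_\ell$. Thus $\mu_\ell\leq\theta\mu_\ell$, and the claim follows by induction.

It remains to study $x_p=\omega_p^t(1)$. Put $d_w(t)=\Tr(F^{1+it}P_w)$, and let $\tau_p$ be $1$ if $a_{p+2}=\bar a_{p+1}$ and $0$ otherwise. By definition, $x_p=r_p\sum_jF_j^{1+it}\omega_{p+1}^t(s_j^*s_j)$, summed over $J_{a_{p+1}}$. We use in turn the second relation of (4.1), then (4.4), then the first relation of (4.1), and obtain
$$x_p=r_p\,d_{a_{p+1}}(t)\,x_{p+1}-\tau_pr_pr_{p+1}\,x_{p+2}.\eqno(4.5)$$

a) Let $t=0$, and let $\omega_p^\circ$ be the functionals corresponding to $\zeta_\nu=\Omega_0$. Then $\omega_p^\circ(1)=1$, so (4.5) gives $r_pd=1+\tau_pr_pr_{p+1}$. For general $\zeta_\nu$ we deduce that
$$x_p-x_{p+1}=\tau_pr_pr_{p+1}(x_{p+1}-x_{p+2}).$$
As $(x_p)$ is bounded and $r_pr_{p+1}\leq q^2$, it is constant. The claim now applies to $\omega_p^0-x_0\,\omega_p^\circ$ and proves a).

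b) Let $w_k=a_1\cdots a_k$. Induction on $k$, using (4.5) and the fusion rules, gives
$$x_0=r_0\cdots r_{k-1}\big(d_{w_k}(t)\,x_k-\tau_{k-1}r_k\,d_{w_{k-1}}(t)\,x_{k+1}\big).$$
By Lemma 4.1, $r_0\cdots r_{k-1}\leq(\kappa d_{w_k})^{-1}$. By Lemma A.1, $d_w(t)/d_w\to0$ as $|w|\to\infty$. Hence $x_0=0$. In the same way every $x_p$ vanishes, and the claim proves b).

\section{Multiplets as sums over paths}

Decompose the unitary representation of $G$ on $\cH$ as
$$\cH=\bigoplus_yH_y\otimes K_y\subset\cF\otimes K,\qquad K=\bigoplus_yK_y.$$
Operators on $\cH$ are extended by zero to $\cF\otimes K$, and operators on $\cF$ act on the first factor. In particular, $\cL_z^t(b)$ is defined for $b\in B(\cH)$.

Let $c$ be a multiplet of type $w=a_1\cdots a_k$. The operator
$$X=\sum_je_j\otimes c_j^*:\cH\to H^w\otimes\cH$$
is an intertwiner, being the adjoint of $\psi\otimes\zeta\mapsto c(\psi)\zeta$. It is annihilated by the caps of $H^w$, and it is an isometry if $c$ is normalized.

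A {\it path} is a sequence of words $\pi=(y_0,\dots,y_k)$ such that, for each $p$, either $y_p=\bar a_py_{p-1}$, a step {\it up}, or $y_{p-1}=a_py_p$, a step {\it down}. It is determined by $y_0$ and its {\it pattern} of ups and downs. Applying $S_{a_1}^\pm,\dots,S_{a_k}^\pm$ in this order, with $+$ for up, we get an isometry $V_\pi:H_{y_0}\to H^w\otimes H_{y_k}$. The $V_\pi$ with given endpoints form an orthonormal basis of the intertwiners between these spaces. Hence
$$X=\sum_\pi V_\pi\otimes T_\pi,\qquad T_\pi:K_{y_0}\to K_{y_k},\quad\|T_\pi\|\leq\|X\|.\eqno(5.1)$$

\noindent{\bf 5.1 Lemma} {\sl Let $b\in\Csp$ and $|z|\to\infty$. If $\varphi(b)=0$, then $\|\cL_z(b)\|\to0$. If $F^{it}$ is not a scalar on $H_u$, then $\|\cL_z^t(b)\|\to0$ whatever the value of $\varphi(b)$.}\medskip

\noindent{\it Proof} We may take $b=c(\psi)^*=(\psi^*\otimes1)X$ with $\psi\in H_w$, and with $w$ non-empty for the first assertion. The paths with a given pattern contribute a term $BT$ to $b$. Here $B=(\psi^*\otimes1)S^\pm_{a_k}\cdots S^\pm_{a_1}\in\cT$. The operator $T$ acts on $H_y\otimes K$ as $1\otimes T_\pi$, where $\pi$ is the path with this pattern starting at $y$, and as zero if there is none. Then $\cL_z^t(BT)=\cL_z^t(B)T'$, where $T'$ is obtained from $T$ by replacing $y$ by $zy$. So it suffices to show that $\|\cL_z^t(B)\|\to0$.

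In the second case this is Proposition 4.2 b). In the first, note that $d_z(\Omega_0,\cL_z(B)\Omega_0)=\Tr(FP_zB)$. This is the scalar product of $\psi$ with the right partial trace of an intertwiner from $H_z$ to $H^w\otimes H_z$. That partial trace is an invariant vector, hence orthogonal to $H_w$. Now apply Proposition 4.2 a).\medskip

A multiplet will be called {\it balanced of degree $m$} if it is normalized, has weight $1$ and has type $\bar vv$ with $|v|=m$. By (2.4), its conjugate is also balanced of degree $m$.\medskip

\noindent{\bf 5.2 Lemma} {\sl If $\cC$ is infinite dimensional, there are balanced multiplets of arbitrarily large degree.}\medskip

\noindent{\it Proof} Suppose the degrees are at most $\ell$. Let $\cE$ be the finite dimensional space spanned by the entries of the multiplets whose types have length at most $2\ell$. There are normalized multiplets $c$, having a weight $W$, whose type $v$ is arbitrarily long. Passing to the normalized conjugate if necessary, we may assume that $W\geq1$. The intertwiner $\psi'\otimes\psi\mapsto\bar c(\psi')c(\psi)$ has weight $1$. By (2.1), its irreducible components have types of the form $\bar v_1v_1$. Hence all the $c_j^*c_l$ lie in $\cE$.

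As $\varphi$ is faithful on $\cE$, there is a constant $C$ with $\|b\|\leq C\varphi(b)$ for positive $b\in\cE$. Expand the projection $XX^*$ as $\sum_rp_r\otimes b_r$, where $(b_r)$ is a fixed basis of $\cE$. For a unit vector $\psi$, the element $\sum_r(\psi,p_r\psi)b_r=c(\psi)^*c(\psi)$ has norm at most $C/d_v$, by (2.4). Thus $\|p_r\|=O(1/d_v)$ for each $r$. For long $v$ this contradicts $\|XX^*\|=1$.\medskip

Now let $c$ be balanced of degree $m$. Let $X_p$ be the part of (5.1) coming from the paths whose last step down is the $p$-th. The paths with no step down make up $X_0$.\medskip

\noindent{\bf 5.3 Lemma} {\sl There is a constant $C$, depending only on $G$, such that
$$\|X_{m+l}\|\leq C\sqrt{l+1}\;q^l,\qquad0\leq l\leq m.$$}

\noindent{\it Proof} By (2.4), applying $\Tr(F^{-1}\,\cdot\,)$ to the factor $H^w$ of $XX^*$ gives $1$. If $\pi$ and $\pi'$ both go from $y$ to $y'$, the same partial trace takes $V_\pi V_{\pi'}^*$ to $\delta_{\pi\pi'}d_y/d_{y'}$ times the identity of $H_{y'}$. Hence $\|T_\pi\|^2\leq d_{y'}/d_y$.

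Call a path {\it sorted} if it takes $r$ steps down and then only steps up. If $r\geq m$, write $v=v_1v_2$ with $|v_1|=r-m$. Then $y=\bar v_2\bar v_1v_1y_1$ and $y'=\bar v_2y_1$ for some word $y_1$. Lemma 4.1 and $\Lambda_a\leq q$ give
$$d_y\geq\kappa\,d_{v_2}d_{\bar v_1v_1y_1}\geq\kappa\,q^{-2(r-m)}d_{v_2}d_{y_1}\geq\kappa\,q^{-2(r-m)}d_{y'}.$$
Since also $\|T_\pi\|\leq1$, every sorted path satisfies $\|T_\pi\|^2\leq\kappa^{-1}q^{2(r-m)_+}$.

Next suppose that $\pi$ goes up at step $p$ and down at step $p+1$. Then $y_{p-1}=y_{p+1}=:y$, and the two letters are $a,\bar a$. Apply the corresponding cap to (5.1). By Schur's lemma it kills the paths with $y_{p-1}\neq y_{p+1}$. On the others we use
$$(R_a^*\otimes1)(1\otimes S_{\bar a}^-)S_a^+=\Lambda_{\bar a}^{-1/2},\qquad(R_a^*\otimes1)(1\otimes S_{\bar a}^+)S_a^-=\pm\sum_{j\in J_a}s_j\Lambda_a^{1/2}s_j^*.$$
On $H_y$ the first is a scalar at least $q^{-1/2}$ and the second a scalar of modulus at most $q^{1/2}$. The cap annihilates $X$, and the isometries of the shortened paths are linearly independent. Hence $\|T_\pi\|\leq q\|T_{\pi'}\|$, where $\pi'$ is $\pi$ with these two steps exchanged, and $T_\pi=0$ if there is no such path $\pi'$.

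Let ${\rm inv}(\pi)$ count the pairs consisting of a step up and a later step down. Iterating the exchange, we find for every path with $r$ steps down that
$$\|T_\pi\|^2\leq\kappa^{-1}q^{2\,{\rm inv}(\pi)+2(r-m)_+}.$$
If the last step down is the $p$-th, it accounts for $p-r$ of these pairs. For given $r$, the sum of $q^{2\,{\rm inv}}$ over the patterns of the first $p-1$ steps is a Gaussian binomial coefficient, so is at most $C_0=\prod_{k\geq1}(1-q^{2k})^{-1}$. Finally, $X_p^*X_p$ acts on $H_y\otimes K_y$ as $1\otimes\sum T_\pi^*T_\pi$, summed over the relevant paths starting at $y$. Therefore
$$\|X_p\|^2\leq\kappa^{-1}C_0\sum_{r\leq p}q^{2(p-r)+2(r-m)_+}.$$
For $p=m+l$ the last sum is at most $(l+(1-q^2)^{-1})q^{2l}$, as required.

\section{The averaging maps}

Let $c$ be balanced of degree $m$ and type $w=a_1\cdots a_{2m}$. Let $E_p$ be the operator on $H^w$ acting as $1$ on the first $p$ letters and as $F^{-2}$ on the others. Write $\rho_j$ for the eigenvalue of $E_m$ on $e_j$. For $b\in B(\cH)$ define
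$$\Psi^t(b)=X^*(E_mF^{it}\otimes b)X=\sum_j\rho_jF_j^{it}\,c_j\,b\,c_j^*,\qquad\Psi=\Psi^0.$$

Put $Y_p=X_0+\cdots+X_p$, a contraction. Let $U_p$ be the isometry obtained by applying $S^+$ for each of the letters $a_{p+1},\dots,a_{2m}$. The ranges of $X_p$ and $Y_p$ lie in that of $1\otimes U_p$. Let $z=\bar a_{2m}\cdots\bar a_{p+1}$ and $\Theta(y)=d_zd_y/d_{zy}$, so that $1\leq\Theta\leq\kappa^{-1}$. Then
$$U_p=\sum_j\epsilon_jF_j^{1/2}e_j\otimes s_{\bar j}\,(\Theta/d_z)^{1/2},$$
and consequently
$$U_p^*(F^{-2+it}\otimes b)U_p=\Theta^{1/2}\cL_z^{-t}(b)\,\Theta^{1/2}.\eqno(6.1)$$
Together with (4.2), this shows that for $\zeta$ in the range of $1\otimes U_p$,
$$\kappa\|\zeta\|^2\leq\|E_p^{1/2}\zeta\|^2\leq\kappa^{-1}\|\zeta\|^2.\eqno(6.2)$$
Note also that $E_p\leq f^{2|p-p'|}E_{p'}$ for all $p,p'$.

With $C$ as in Lemma 5.3, set $\varepsilon_L=C\kappa^{-1/2}\sum_{l>L}\sqrt{l+1}\,\theta^l$. This tends to $0$ as $L\to\infty$. Let $0\leq L\leq m$ and $p=m+L$. For $L<l\leq m$, (6.2) bounds both $\|E_m^{1/2}X_{m+l}\|$ and $\|E_p^{1/2}X_{m+l}\|$ by $f^l\kappa^{-1/2}\|X_{m+l}\|$. Summing over $l$, we get
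$$\|X-Y_p\|,\quad\|E_m^{1/2}(X-Y_p)\|,\quad\|E_p^{1/2}(X-Y_p)\|\ \leq\ \varepsilon_L.\eqno(6.3)$$

\noindent{\it Proof of Theorem 3.4} We use the maps $\Psi$ of any sequence of balanced multiplets whose degrees tend to infinity. Such a sequence exists by Lemma 5.2.

a) Taking $L=0$ in (6.2) and (6.3) gives $\|E_m^{1/2}X\|\leq\kappa^{-1/2}+\varepsilon_0=:\gamma_1^{1/2}$. For the lower bound, fix $L$ so large that $\kappa^{1/2}(1-\varepsilon_L)>\varepsilon_L$, and discard the multiplets with $m<L$. For a unit vector $\zeta\in\cH$,
$$\|E_m^{1/2}X\zeta\|\geq f^{-L}\|E_p^{1/2}X\zeta\|\geq f^{-L}\big(\kappa^{1/2}(1-\varepsilon_L)-\varepsilon_L\big)=:\gamma_0^{1/2}.$$

b) Now let $L\leq m$ be arbitrary. By (6.3), replacing $X$ by $Y_p$ in the definition of $\Psi^t(b)$ causes an error of at most $C'\varepsilon_L\|b\|$, where $C'$ depends only on $G$. On the first $p$ letters, $E_mF^{it}$ has norm at most $f^{2L}$. So (6.1) gives
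$$\|\Psi^t(b)\|\leq f^{2L}\kappa^{-1}\|\cL_z^{-t}(b)\|+C'\varepsilon_L\|b\|,\qquad|z|=m-L.\eqno(6.4)$$
Take $t=0$ and $b\in\Csp$ with $\varphi(b)=0$. Let first $m$ and then $L$ tend to infinity. By Lemma 5.1, $\|\Psi(b)\|\to0$. This proves b) on $\Csp$, and it extends to $\cC_r$ by a).

c) We have $c_j^*c_j=F_j\bar c_{\bar j}\bar c_{\bar j}^*$. If $j',j''$ are the two halves of $j$, then $\rho_j=F_{j''}^{-2}$ and $\rho_{\bar j}=F_{j'}^2$. Thus $\rho_jF_j^2=\rho_{\bar j}$. For a KMS state $\omega$ we get
$$\omega(\Psi(b))=\sum_j\rho_jF_j\,\omega(bc_j^*c_j)=\omega(bh),\qquad h=\sum_j\rho_{\bar j}\,\bar c_{\bar j}\bar c_{\bar j}^*.$$
Here $h$ is the element $\Psi(1)$ belonging to the balanced multiplet $\bar c$, so $\gamma_0\leq h\leq\gamma_1$. By (2.3), $\omega(hb)=\omega(bh)$ for all $b$. The same then holds for $(h-\gamma_0)^{1/2}$ and $(\gamma_1-h)^{1/2}$. Hence $\gamma_0\omega(b)\leq\omega(bh)\leq\gamma_1\omega(b)$ for $b\geq0$.\medskip

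\noindent{\it Proof of Theorem 3.1} The duals of $B_u(Q)$ and $A_u(Q)$ are torsion free \cite{Voigt}, \cite{AD}. This means that a finite dimensional $C^*$--algebra with an ergodic action of $G$ is $B(H)$ for some representation $H$ of $G$. In that case a) and b) are clear. So let $\cC$ be infinite dimensional.

a) A non-zero closed ideal contains a positive $b$ with $\varphi(b)>0$. It contains each $\Psi(b)$, and by Theorem 3.4 these are eventually invertible.

b) Let $\omega$ be a KMS state and $b\geq0$. By Theorem 3.4,
$$\gamma_1\omega(b)\geq\omega(\Psi(b))\geq\gamma_0\varphi(b)-o(1).$$
So every KMS state dominates $(\gamma_0/\gamma_1)\varphi$. Let $\lambda$ be the largest number with $\omega\geq\lambda\varphi$. If $\lambda<1$, we may apply this to the KMS state $(\omega-\lambda\varphi)/(1-\lambda)$ and contradict maximality. Hence $\omega=\varphi$.

If $Z$ is a non-zero central projection of $M$, then $\varphi(Z\,\cdot\,)/\varphi(Z)$ restricts to a KMS state of $\cC_r$. By normality it agrees with $\varphi$ on $M$. Therefore $\varphi(1-Z)=0$ and $Z=1$.

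c) For $b\in M$ we have $\Psi^t(b)^*\Psi^t(b)\leq\gamma_1\Psi(b^*b)$. Theorem 3.4 c) extends to $M$ by normality, so $\|\Psi^t(b)\Omega\|\leq\gamma_1\|b\Omega\|$. Approximate $b\Omega$ by vectors of $\Csp\Omega$ and use (6.4) and Lemma 5.1. We find that $\Psi(b)\Omega\to0$ if $\varphi(b)=0$. We also find that $\Psi^t(b)\Omega\to0$ for all $b\in M$, if $F^{it}$ is not a scalar on $H_u$.

Suppose $\sigma_t={\rm Ad}\,Z$ for a unitary $Z\in M$. Then $Zc_j^*=F_j^{-it}c_j^*Z$, so $\Psi^t(Z)=\Psi(1)Z$ and $\|\Psi^t(Z)\Omega\|\geq\gamma_0$. Hence $F^{it}$ is a scalar on $H_u$, and it is the inverse scalar on $H_{\bar u}$. It follows that $F^{it}=1$ on $H^{\bar vv}$ and $\Psi^t=\Psi$. Now
$$\gamma_0\|(Z-\varphi(Z))\Omega\|\leq\|\Psi(1)(Z-\varphi(Z))\Omega\|=\|\Psi(Z-\varphi(Z))\Omega\|\to0.$$
Thus $Z$ is a scalar and $\sigma_t$ is the identity. If $M$ is semifinite, every $\sigma_t$ is inner, so $\varphi$ is a trace. This completes the proof.

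\section{The translation action of $B_u(Q)$}

Let $G=B_u(Q)$ act on itself by translation. For $\eta,\psi\in H_y$ let $u^y_{\eta,\psi}$ be the corresponding coefficient, antilinear in $\eta$. If $\eta$ is a unit eigenvector of $F$, then $\psi\mapsto u^y_{\eta,\psi}$ is a normalized multiplet whose weight is the eigenvalue. By the orthogonality relations,
$$u^y_{\eta,\psi}\Omega\mapsto d_y^{-1/2}\,\psi\otimes\overline{F^{-1/2}\eta}$$
is a unitary identifying $K_y$ with $\overline{H_y}$. Coefficients multiply according to
$$u^w_{\xi,\xi'}\,u^{y}_{\eta,\psi}=\sum_{\pi\text{ ending at }y}u^{y_0}_{V_\pi^*(\xi\otimes\eta),\,V_\pi^*(\xi'\otimes\psi)}.\eqno(7.1)$$

For $j\in J_u$ let $N_j=1\otimes\overline{s_js_j^*}$, acting on $\cH$. These positive operators add up to the projection onto $\Omega^\perp$. They play the part of the sets of words with a given first letter in Murray and von Neumann's argument for free groups \cite{MvN}. Write $r(b)$ for right multiplication by $b\in\Csp$. The next lemma is a form of a known property of the boundary of the dual of $G$, see \cite{VV}, \cite{HN}.\medskip

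\noindent{\bf 7.1 Lemma} {\sl $[N_j,r(b)]$ is compact for each $b\in\Csp$.}\medskip

\noindent{\it Proof} We may take $b=u_{e_h,e_l}$, as these elements generate $\Csp$. Define $s_h'\eta=P_{yu}(\eta\otimes e_h)$ for $\eta\in H_y$. Decomposing $H_y\otimes H_u$ into its two irreducible summands gives
$$r(b)=(s_l'\otimes\overline{s_h'})\,g+(s_{\bar l}'^{\,*}\otimes\overline{s_{\bar h}'^{\,*}})\,g',$$
where $g$ and $g'$ are bounded functions of $y$. Now $s_j$ commutes with $s_h'$. By Lemma 4.1, applied with $\xi=\eta$, the commutator $[s_j^*,s_h']$ has norm at most $q^{|y|-1}$ on $H_y$. Hence the norm of $[N_j,r(b)]$ on the finite dimensional space $H_y\otimes K_y$ tends to $0$ as $|y|\to\infty$. The commutator changes $|y|$ by one, so it is compact.\medskip

\noindent{\bf 7.2 Lemma} {\sl For each $j\in J_u$ there is a sequence of balanced multiplets, with degrees tending to infinity, such that $\|\Psi(N_j)\|\to0$.}\medskip

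\noindent{\it Proof} Choose $l\neq j$ and then, using $n\geq3$, $h\notin\{l,\bar l\}$. For even $m$ let $\beta$ be the multi-index $(h,l,\bar h,\bar l)$ repeated $m/2$ times. No two adjacent indices are conjugate, so $e_\beta\in H_w$, where $w=u^{2m}$. Moreover $F_\beta=1$. Thus $c(\psi)=u^w_{e_\beta,P_w\psi}$ is balanced of degree $m$. By (7.1), $T_\pi$ is a scalar multiple of the complex conjugate of $(e_\beta^*\otimes1)V_\pi$.

Let $L<m$ and $p=m+L$. For the paths occurring in $Y_p$, the last $m-L$ steps go up. So the range of $(e_\beta^*\otimes1)V_\pi$ lies in $s_\xi\cF$, where $\xi\in H_{u^{m-L}}$ is a product basis vector beginning with $e_l$. By Lemma 4.1,
$$\|s_j^*s_\xi\eta\|\leq q^{m-L-1}\|\eta\|\leq\kappa^{-1/2}q^{m-L-1}\|s_\xi\eta\|.$$
Hence $\|N_j^{1/2}Y_p\|\leq\kappa^{-1/2}q^{m-L-1}$. Since $N_j$ acts only on $K$, the range of $N_j^{1/2}Y_p$ still lies in that of $1\otimes U_p$. By (6.2) and (6.3),
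$$\|\Psi(N_j)\|^{1/2}=\|E_m^{1/2}N_j^{1/2}X\|\leq f^L\kappa^{-1}q^{m-L-1}+\varepsilon_L.$$
Let $m$ and then $L$ tend to infinity.\medskip

\noindent{\it Proof of Theorem 3.3} Simplicity and factoriality are contained in Theorem 3.1. For fullness it suffices to show that a bounded sequence $Z_\nu\in M$ with $\varphi(Z_\nu)=0$ and $[Z_\nu,b]\Omega\to0$ for all $b\in\Csp$ satisfies $\zeta_\nu:=Z_\nu\Omega\to0$. Every weak cluster point of $(Z_\nu)$ is central, hence zero, so $\zeta_\nu\to0$ weakly.

Fix $j$ and one of the multiplets of Lemma 7.2, of large degree. Then $c_\alpha^*\zeta_\nu-r(c_\alpha^*)\zeta_\nu\to0$ for each multi-index $\alpha$. By Lemma 7.1, $[N_j^{1/2},r(c_\alpha^*)]$ is compact and so sends $\zeta_\nu$ to a null sequence. Therefore
$$(\zeta_\nu,\Psi(N_j)\zeta_\nu)=\sum_\alpha\rho_\alpha\|r(c_\alpha^*)N_j^{1/2}\zeta_\nu\|^2+o(1).$$
For $\zeta=b\Omega$ we have $\sum_\alpha\rho_\alpha\|r(c_\alpha^*)\zeta\|^2=\varphi(\Psi(b^*b))\geq\gamma_0\|\zeta\|^2$, and the inequality extends to $\cH$ by continuity. Thus
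$$\gamma_0\limsup_\nu\,(\zeta_\nu,N_j\zeta_\nu)\leq\|\Psi(N_j)\|\sup_\nu\|\zeta_\nu\|^2.$$
By Lemma 7.2 the left side is zero. Summing over $j$ gives $\zeta_\nu\to0$, so $M$ is full.

The modular group multiplies $u_{e_h,e_l}$ by $(F_hF_l)^{it}$. By Theorem 3.1 c), Connes' invariant $T(M)$ is therefore the annihilator of $\Gamma$. Moreover $M$ is of type $II_1$ if $\Gamma$ is trivial and of type $III$ otherwise. A full factor is never of type $III_0$ \cite{Connes2}. The invariant $T$ equals $(2\pi/\log\lambda){\mathbb Z}$ for type $III_\lambda$ and $\{0\}$ for type $III_1$ \cite{Connes1}. This gives the stated types.

\section{Outlook}

Two questions remain open here. For $n=2$ the general theorem is false, and we have not determined which individual actions are simple or factorial. For $B_u(Q)$, exchanging the roles of the two functors in the construction of \cite{PR} suggests that the answer should be read off from the weighted graph of \cite{DY}.

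For a general action of type $III$, Theorem 3.1 computes $T(M)$ but does not exclude type $III_0$. The argument of Section 7 cannot apply to all actions, since Wang's examples on injective factors are not full.

\section*{Appendix}

We prove the estimate on $d_w(t)=\Tr(F^{1+it}P_w)$ used in Proposition 4.2 b).\medskip

\noindent{\bf A.1 Lemma} {\sl If $F^{it}$ is not a scalar on $H_u$, then $d_w(t)/d_w\to0$ as $|w|\to\infty$.}\medskip

\noindent{\it Proof} Cut $w$ into maximal blocks in which adjacent letters are conjugate. Then $H_w$ is the tensor product of the spaces of the blocks, so the ratio is multiplicative. Let $az$ be a block and $\eta\in H_z$ an eigenvector of $F$. By Lemma 4.1 the vectors $s_j\eta$, $j\in J_a$, are non-zero. So $F^{it}$ is not a scalar on $H_{az}$ and $|d_{az}(t)|<d_{az}$. It therefore suffices to treat a single block with a given first letter, whose length $k$ tends to infinity.

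Write $D_k$ for the corresponding value of $d_w(t)$. The fusion rules give
$$D_{k+2}=\Sigma D_k-D_{k-2},\qquad\Sigma=d_u(t)\,d_{\bar u}(t)-2.$$
As $d_w\geq q^{-k}$, we need only show that both roots of $\lambda+\lambda^{-1}=\Sigma$ have modulus less than $q^{-2}$. This means that $\Sigma$ lies strictly inside the ellipse with real and imaginary semi-axes $q^{-2}+q^2=d^2-2$ and $q^{-2}-q^2$.

Let $N$ be the Euclidean norm on the plane for which this ellipse is the circle of radius $d^2-2$, so that $N(1)=1$. If $q^2<|\lambda|<q^{-2}$, the point $\lambda+\lambda^{-1}$ lies on a flatter ellipse with real semi-axis $|\lambda|+|\lambda|^{-1}$. Hence $N(\lambda+\lambda^{-1})\leq|\lambda|+|\lambda|^{-1}$, with equality only for real $\lambda$. Now, summing over pairs in $J_u$,
$$\Sigma=n-2+\sum_{j<l}(\lambda_{jl}+\lambda_{jl}^{-1}),\qquad\lambda_{jl}=(F_j/F_l)^{1+it},$$
and $|\lambda_{jl}|^{\pm1}\leq f^2<q^{-2}$ by Lemma 2.1. Therefore
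$$N(\Sigma)\leq n-2+\sum_{j<l}(F_j/F_l+F_l/F_j)=d^2-2.$$
Since $N$ is strictly convex and $n>2$, equality would force every $\lambda_{jl}$ to be positive. Then $F^{it}$ would be a scalar on $H_u$, contrary to assumption.

\end{document}
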